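\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{{\mathbb F}_2}
\newcommand{\R}{{\mathbb R}}
\newcommand{\si}{{\mathcal S}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cI}{{\mathcal I}}
\DeclareMathOperator{\tr}{tr}

\title{Mod-two cohomology rings of unordered configuration spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the mod-two cohomology ring of the space of $n$ unordered points in a manifold, for all $n$ and all smooth manifolds of finite type. It is a quotient of the cohomology of the $n$th extended power, and every relation is obtained by norms and transfers from Haefliger's relations for two points. We deduce that for a closed manifold these rings depend only on the cohomology of the manifold as an algebra over the Steenrod algebra, so they are homotopy invariants. We also give an explicit basis, and generators for the Fadell--Husseini index of Euclidean configuration spaces. The proof combines transfer products, a basis of the Dickson algebra consisting of transfers of Euler classes, and a simplicial model which reduces the general case to that of Euclidean space.
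\end{abstract}

\maketitle

\section{Introduction}

Let $B_nM$ be the space of $n$-element subsets of a manifold $M$. Its mod-two Betti numbers have been known since the work of L\"offler and Milgram \cite{LM88} and of B\"odigheimer, Cohen and Taylor \cite{BCT89}. They depend only on the dimension and the mod-two Betti numbers of $M$. Those calculations leave open the cup product, which depends on finer invariants. We determine it in Theorem~\ref{T:main}, for all $n$ and all manifolds of finite type, closed or not, orientable or not.

Earlier results on this ring mostly concern two points or Euclidean space. Haefliger \cite{Hae61} described $H^*(B_2M)$ for closed $M$. Fuks \cite{Fuk70} treated the plane. For $\R^d$ the product is implicit in Cohen's calculation of homology \cite{CLM76}. It was studied through restriction maps by H\uhorn{}ng \cite{Hun90}, whose account was corrected by Blagojevi\'c, Cohen, Crabb, L\"uck and Ziegler \cite{BCCLZ21}. For $\R^\infty$, that is for symmetric groups, Giusti, Salvatore and Sinha \cite{GSS12} gave a presentation using a second product, defined by transfer. Guerra, Salvatore and Sinha \cite{GSS24} did the same for the extended powers $E\si_n\times_{\si_n}M^n$. To our knowledge, no description was available for an arbitrary number of points in a general closed manifold, and it was not known whether these rings are homotopy invariants. The spaces $B_nM$ themselves are not, by the example of Longoni and Salvatore \cite{LS05}.

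We show that $H^*(B_nM)$ is the quotient of the equivariant cohomology $H^*_{\si_n}(M^n)$ by relations which all originate with two points. Let $J\subset H^*_{\si_2}(M^2)$ be Haefliger's ideal of classes supported on the diagonal. For $z\in J$ the external power $P_a(z)$ is supported where $a$ pairs of points collide. So for any $c\in H^*(\si_a)$ the class
$$\theta(c,z)=\tr_{\si_2\wr\si_a}^{\si_{2a}}\bigl(c\cdot P_a(z)\bigr)$$
vanishes on $B_{2a}M$. These classes, with $a$ a power of two, generate all relations under the transfer product.

When $M$ is closed, $J$ is determined by cup products and Steenrod squares in $M$, and homotopy invariance follows in Corollary~\ref{C:invariance}. When $M=\R^d$, the ideal of relations is the Fadell--Husseini index of the ordered configuration space. Blagojevi\'c, L\"uck and Ziegler \cite{BLZ15} computed such indices for groups of prime order and estimated them for elementary abelian groups. Corollary~\ref{C:index} gives the mod-two index for the full symmetric group, with a number of generators bounded independently of $d$.

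Our strategy is to treat all $n$ at once. Under the transfer product the direct sum of the $H^*(B_nM)$ turns out to be an exterior algebra, so it suffices to work with indecomposables. For Euclidean space these are quotients of Dickson algebras, and the main calculation is that transfers of Euler classes give a triangular basis of each Dickson algebra. For general $M$ the indecomposables are filtered, with one Euclidean layer for each element of a basis of $H^*(M)$. We set up the products, the Dickson calculation and the filtration in the next three sections. The last two sections give the presentation and examples.

\tableofcontents

\section{Product structures on extended powers}\label{S:products}

All homology and cohomology has coefficients in $\F$. A manifold $M$ is always the interior of a compact smooth $d$-manifold, whose boundary may be empty. We write $H=H^*(M)$. The symmetric group $\si_n$ acts freely on the open set of $n$-tuples of distinct points, so restriction to that set defines a map of rings
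$$r\colon H^*_{\si_n}(M^n)\longrightarrow H^*(B_nM)$$
which commutes with Steenrod operations.

\subsection{Transfer products and external powers}

We write $G\wr\si_a=G^a\rtimes\si_a$. For a $G$-space $Y$, let
$$P_a\colon H^j_G(Y)\to H^{aj}_{G\wr\si_a}(Y^a)$$
be the external power of Steenrod and Evens, which restricts to $z\mapsto z\times\cdots\times z$ on $G^a$.

We use Nakaoka's theorem \cite{Nak61}; see also \cite{Lea97}. For $G\subset\si_n$ and a space or pair $Y$ of finite type, there is a natural isomorphism of rings
\begin{equation}\label{E:nakaoka}
H^*_G(Y^n)\cong H^*\bigl(G;H^*(Y)^{\otimes n}\bigr).
\end{equation}
It comes from a chain equivalence between the cochains of $Y$ and their cohomology. It is therefore compatible with restrictions, transfers, cross products and external powers.

\begin{definition}
Let $A(M)=\bigoplus_{n\ge0}H^*_{\si_n}(M^n)$, and call $n$ the weight. The transfer product of classes of weights $m$ and $n$ is
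$$x\odot y=\tr_{\si_m\times\si_n}^{\si_{m+n}}(x\times y).$$
\end{definition}

This product, which goes back to Strickland and Turner \cite{ST97}, is associative and commutative. We write $Q$ for the indecomposables of an algebra graded by weight.

\begin{lemma}\label{L:squares}
If $x\in A(M)$ has positive weight then $x\odot x=0$.
\end{lemma}

\begin{proof}
We may assume that $x$ is homogeneous, of weight $m$. Then $x\times x$ is the restriction of $P_2(x)$ to a subgroup of index two in $\si_m\wr\si_2$. So its transfer to $\si_m\wr\si_2$ is already zero.
\end{proof}

\subsection{Relations for two points}

Let $\Delta\subset M^2$ be the diagonal, and write $H^*(\si_2)=\F[u]$. The equivariant Gysin map of $\Delta$ is an $\F[u]$-linear map
$$\delta\colon H[u]\longrightarrow H^*_{\si_2}(M^2)$$
of degree $d$. We denote its image by $J$. By the Gysin sequence, $J$ is the kernel of $r$ in weight two. The following description is essentially Haefliger's \cite{Hae61}.

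\begin{proposition}\label{P:haefliger}
Let $[\Delta]\in H\otimes H$ be the class dual to the diagonal. For $x\in H$, the class $\delta(x)$ is the unique one which restricts to
$$(x\otimes1)\cdot[\Delta]\in H^*(M^2)\qquad\text{and}\qquad x\cdot\sum_jw_j(M)\,u^{d-j}\in H^*_{\si_2}(\Delta).$$
\end{proposition}

\begin{proof}
The first formula is the non-equivariant Gysin map. The second is multiplication by the Euler class of the normal bundle, which is $TM$ tensored with the sign representation.

For uniqueness, let $\{x_i\}$ be a homogeneous basis of $H$. By \eqref{E:nakaoka} the classes $x_i\odot x_j$ with $i<j$ and the classes $u^kP_2(x_i)$ form a basis of $H^*_{\si_2}(M^2)$. The former vanish on the diagonal and are independent in $H^*(M^2)$. The latter are independent on the diagonal, by Steenrod's formula
\begin{equation}\label{E:steenrod}
P_2(x)|_\Delta=\sum_ju^{|x|-j}Sq^jx.\qedhere
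\end{equation}
\end{proof}

\subsection{Propagating the relations}

\begin{definition}\label{D:ideal}
For $c\in H^*(\si_a)$ and homogeneous $z\in J$, set
$$\theta(c,z)=\tr_{\si_2\wr\si_a}^{\si_{2a}}\bigl(c\cdot P_a(z)\bigr)\in H^*_{\si_{2a}}(M^{2a}).$$
Let $I(M)\subset A(M)$ be the $\odot$-ideal generated by these classes for $a=1,2,4,\dots$.
\end{definition}

We say that a class is supported on a closed invariant subspace if it restricts to zero on the complement.

\begin{proposition}\label{P:supports}
The $\odot$-ideal $I(M)$ is also generated by the transfers to $\si_{2a}$ of all classes in $H^*_{\si_2\wr\si_a}(M^{2a})$ supported on $\Delta^a$, for all $a\geq1$.
\end{proposition}

\begin{proof}
The pair $(M^{2a},M^{2a}\setminus\Delta^a)$ is the $a$th power of $(M^2,M^2\setminus\Delta)$. Applying \eqref{E:nakaoka} to the Borel construction of the latter pair, we see that the classes supported on $\Delta^a$ form the subspace $H^*(\si_a;J^{\otimes a})$. This contains every $c\cdot P_a(z)$.

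Conversely, a homogeneous basis of $J$ makes $J^{\otimes a}$ a permutation module whose stabilizers are Young subgroups. Each Young subgroup contains one of odd index whose blocks have sizes $a_i$ which are powers of two. So $H^*(\si_a;J^{\otimes a})$ is spanned by transfers of cross products of classes $c_i\cdot P_{a_i}(z_i)$. Transferring further to $\si_{2a}$ gives transfer products of the $\theta(c_i,z_i)$.
\end{proof}

\section{Dickson algebras and Euclidean space}\label{S:dickson}

In this section $M=\R^q$, with $q\ge0$. Thus $A(M)=\bigoplus_nH^*(\si_n)$ and $J=(u^q)$.

\subsection{Indecomposables}

Let $E=E_k=(\mathbb Z/2)^k$, embedded in $\si_{2^k}$ through its action on itself. We identify the characters of $E$ with $H^1(E)$. The Dickson algebra $D_k=H^*(E)^{GL(E)}$ is polynomial on the coefficients $\kappa_0,\dots,\kappa_{k-1}$ of
$$f_E(t)=\prod_{\chi\in H^1(E)}(t+\chi)=\sum_{i=0}^k\kappa_i\,t^{2^i},\qquad\kappa_k=1.$$
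The class $\kappa_i$ is the restriction of the Stiefel--Whitney class $w_{2^k-2^i}$ of the permutation representation of $\si_{2^k}$. For a sequence $m=(m_0,\dots,m_{k-1})$ of non-negative integers we write
$$|m|=\sum_im_i,\qquad\kappa^m=\prod_i\kappa_i^{m_i},\qquad w^m=\prod_i(w_{2^k-2^i})^{m_i}\in H^*(\si_{2^k}).$$

The next result is well known; see \cite{Mui75,GSS12}. We recall a proof.

\begin{proposition}\label{P:indecomposables}
The $\odot$-indecomposables of $\bigoplus_nH^*(\si_n)$ vanish unless $n$ is a power of two. Restriction to $E_k$ identifies those of weight $2^k$ with $D_k$.
\end{proposition}

\begin{proof}
If $n$ is not a power of two then $\si_n$ has a proper Young subgroup of odd index, from which the transfer is onto.

Let $n=2^k$. The restriction to $E_k$ has image $D_k$. Transfers from proper subgroups of an elementary abelian group are zero. So by the double coset formula, transfers from intransitive subgroups of $\si_n$ restrict to zero on $E_k$.

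Conversely, consider the Sylow subgroup $K_k=K_{k-1}\wr\si_2$, which contains $E_k$. Modulo transfers from $K_{k-1}^2$, its cohomology is spanned by the classes $u^iP_2(z)$, and $P_2$ is additive. Moreover $P_2$ takes a transfer from $L$ to a transfer from $L\wr\si_2$, which is intransitive if $L$ is. So modulo transfers from intransitive subgroups, $H^*(K_k)$ is spanned by the classes $u^{i_1}P_2(u^{i_2}P_2(\cdots u^{i_k}))$. By \eqref{E:steenrod} and induction, these have linearly independent restrictions to $E_k$. Thus if $y\in H^*(\si_n)$ vanishes on $E_k$, then $y|_{K_k}$ is a sum of transfers from intransitive subgroups. Hence so is $y=\tr(y|_{K_k})$, which means that $y$ is decomposable.
\end{proof}

\subsection{A basis of transfers}

Let $k\geq1$. For non-zero $v\in E$, regard $H^*(E/v)$ as a subring of $H^*(E)$. Let $\kappa_{0,v},\dots,\kappa_{k-1,v}$ be the coefficients of $f_{E/v}$, so that $\kappa_{k-1,v}=1$. Let $e_v$ be the product of the characters $\chi$ with $\chi(v)=1$.

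\begin{definition}
For $m=(m_0,\dots,m_{k-1})$ let
$$T_m=\sum_{v\ne0}e_v^{\,|m|}\prod_{i=0}^{k-1}\kappa_{i,v}^{\,m_i}\in D_k.$$
\end{definition}

\begin{proposition}\label{P:transferformula}
If $|m|\ge q$ then $T_m$ is the restriction to $E_k$ of an element of $I(\R^q)$.
\end{proposition}

\begin{proof}
Let $a=2^{k-1}$ and $c=w^{(m_0,\dots,m_{k-2})}\in H^*(\si_a)$. Since $u^{|m|}\in J$, the class $\theta(c,u^{|m|})$ lies in $I(\R^q)$. We restrict it using the double coset formula.

The cosets of $\si_2\wr\si_a$ in $\si_{2a}$ are the perfect matchings of the set $E$. Only those fixed by $E$ contribute, and these are the matchings $\{y,y+v\}$ for $v\ne0$. For such a matching, $E$ permutes the pairs through the regular action of $E/v$. So $c$ restricts to $\prod_i\kappa_{i,v}^{m_i}$. The class $P_a(u)$ is the Euler class of the signed permutation representation of $\si_2\wr\si_a$. This restricts to the space of real functions on $E$ which change sign under translation by $v$, so $P_a(u)$ restricts to $e_v$. Summing over $v$ gives $T_m$.
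\end{proof}

The following triangularity is similar in spirit to Kahn and Priddy's analysis of the transfer in the homology of symmetric groups \cite{KP78}. We order sequences lexicographically, comparing $m_0$ first.

\begin{theorem}\label{T:triangular}
The class $T_m$ is the sum of $\kappa^m$ and monomials $\kappa^{m'}$ of the same degree with $m'>m$.
\end{theorem}

\begin{proof}
Each $e_v\kappa_{i,v}$ has the same degree as $\kappa_i$, so $T_m$ and $\kappa^m$ have the same degree. The product $e_v\kappa_{0,v}$ is the product of all non-zero characters, namely $\kappa_0$. Therefore
$$T_m=\kappa_0^{m_0}\,T_{(0,m_1,\dots,m_{k-1})},$$
and we may assume that $m_0=0$. If $m=0$ then $T_m=2^k-1=1$. This covers the case $k=1$. We proceed by induction on $k$, with $m_0=0$ and $m\ne0$.

Restrict to a subgroup $E'$ of index two. Each character of $E'$ has two extensions to $E$, so $f_E$ restricts to $f_{E'}^2$. Using primes for the classes associated to $E'$, this says that $\kappa_0\mapsto0$ and $\kappa_i\mapsto(\kappa'_{i-1})^2$ for $i\geq1$. In particular the kernel of restriction on $D_k$ is generated by $\kappa_0$.

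If $v\notin E'$, then the character with kernel $E'$ is a factor of $e_v$. Since $|m|>0$, the corresponding term of $T_m$ restricts to zero. If $v\in E'$, then $e_v\mapsto(e'_v)^2$ and $\kappa_{i,v}\mapsto(\kappa'_{i-1,v})^2$ for $i\ge1$. Thus $T_m$ restricts to the square of $T'_{(m_1,\dots,m_{k-1})}$. By induction, the monomials of $T_m$ which are not divisible by $\kappa_0$ are $\kappa^m$ and larger ones. Those which are divisible by $\kappa_0$ are larger as well.
\end{proof}

\subsection{Configurations in Euclidean space}

We recall Cohen's calculation \cite[Chapter~III]{CLM76}. For $q\ge1$, the Pontryagin ring $\bigoplus_nH_*(B_n\R^q)$ injects into $\bigoplus_nH_*(\si_n)$. It is polynomial on classes
$$Q_{i_1}\cdots Q_{i_k}\iota,\qquad k\ge0,\quad0<i_1\le\dots\le i_k<q,$$
of weight $2^k$ and degree $\sum_j2^{j-1}i_j$.

\begin{definition}
Let $G_q$ consist of the unit class in $H^0(\si_1)$ and the classes $w^m\in H^*(\si_{2^k})$ with $k\ge1$ and $|m|<q$.
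\end{definition}

\begin{theorem}\label{T:euclidean}
The map $r$ induces an isomorphism $A(\R^q)/I(\R^q)\to\bigoplus_nH^*(B_n\R^q)$. Under the transfer product, $A(\R^q)/I(\R^q)$ is the exterior algebra on $G_q$.
\end{theorem}

\begin{proof}
The elements of $I(\R^q)$ are supported where two points coincide, so $r$ vanishes on them. By Cohen's result $r$ is onto, which is also clear for $q=0$.

By Propositions~\ref{P:indecomposables} and \ref{P:transferformula}, the indecomposables of $A/I$ of weight $2^k>1$ are a quotient of $D_k$ in which $T_m=0$ whenever $|m|\ge q$. By Theorem~\ref{T:triangular} they are spanned by the $\kappa^m$ with $|m|<q$. So by Lemma~\ref{L:squares}, $A/I$ is a quotient of the exterior algebra on $G_q$.

It remains to compare Poincar\'e series, which is immediate for $q=0$. For $q\geq1$, a polynomial algebra has the same series as the exterior algebra on the $2^j$th powers of its generators. Since $Q_0$ is squaring, these powers are indexed by the sequences $0\le i_1\le\dots\le i_k<q$. Setting $i_0=0$ and $m_j=i_{j+1}-i_j$ gives a bijection with $G_q$. It preserves weight, and it preserves degree because $\sum_j2^{j-1}i_j=\sum_jm_j(2^k-2^j)$.
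\end{proof}

\section{Simplicial models}\label{S:simplicial}

Poincar\'e duality turns $r$ into a map which makes sense for any finite complex. This lets us separate the cohomology classes of $M$ from one another. The resulting model for $B_nM$ is a linear form of the truncated symmetric products of \cite{LM88}; compare \cite{RW24}.

\subsection{Two algebras associated to a complex}

Let $X$ be a finite pointed simplicial set. Let $V=\widetilde\F[X]$ be the simplicial vector space with basis the simplices other than the base point. For a finite group $G$ and a simplicial $\F G$-module $W$, write $h_j(G;W)$ for the hypercohomology of $G$, in degree $-j$, with coefficients in the normalized chains of $W$. These chains are bounded in all of our examples.

\begin{definition}
Let $Z_n\subset V^{\otimes n}$ be spanned by the tuples of simplices with a repeated entry. Set
$$\cA(X)=\bigoplus_nh_*(\si_n;V^{\otimes n}),\qquad\cB(X)=\bigoplus_nh_*(\si_n;V^{\otimes n}/Z_n).$$
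Both are commutative algebras under cross product followed by transfer, and the projection $r\colon\cA(X)\to\cB(X)$ is a natural map of algebras.

The diagonal of $X$ defines a map $V^{\otimes a}\to V^{\otimes2a}$ of $\si_2\wr\si_a$-modules, where the action on the source is through $\si_a$. Let $\cI(X)$ be the ideal generated by the images of the composites
\begin{equation}\label{E:gysin}
h_*(\si_2\wr\si_a;V^{\otimes a})\longrightarrow h_*(\si_2\wr\si_a;V^{\otimes2a})\xrightarrow{\ \tr\ }h_*(\si_{2a};V^{\otimes2a}),\qquad a\ge1.
\end{equation}
\end{definition}

The ideal $\cI(X)$ is natural in $X$. It lies in the kernel of $r$, because the diagonal lands in $Z_{2a}$.

\begin{proposition}\label{P:duality}
Suppose that $X$ triangulates the one-point compactification $M^+$, which has a disjoint base point if $M$ is closed. Then there are isomorphisms
$$\cA(X)\cong A(M),\qquad\cB(X)\cong\bigoplus_nH^*(B_nM),$$
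which take degree $j$ in weight $n$ to degree $nd-j$ and commute with $r$. The first preserves transfer products and takes $\cI(X)$ to $I(M)$.
\end{proposition}

\begin{proof}
The smash power $X^{\wedge n}$ triangulates $(M^n)^+$, and $V^{\otimes n}=\widetilde\F[X^{\wedge n}]$. Let $G\subset\si_n$ and let $K\subset X^{\wedge n}$ be a pointed $G$-subcomplex. Mod-two orientations are unique, so Poincar\'e--Lefschetz duality is equivariant. It gives
\begin{align*}
h_j(G;\widetilde\F[K])&\cong H_G^{nd-j}(M^n,M^n\setminus K),\\
h_j(G;\widetilde\F[X^{\wedge n}/K])&\cong H_G^{nd-j}(M^n\setminus K),
\end{align*}
compatibly with exact sequences, transfers, cross products and external powers. Take $K$ to be the base point, the subcomplex of tuples with a repeated entry, and the compactification of $\Delta^a$. In the last case, apply Proposition~\ref{P:supports}.
\end{proof}

Write $S^q$ for the $q$-simplex modulo its boundary. Theorem~\ref{T:euclidean} now says that $\cA(S^q)/\cI(S^q)\cong\cB(S^q)$, and that this algebra is exterior on $G_q$.

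\subsection{Dependence on homology}

\begin{proposition}\label{P:exponential}
The functors $\cA$ and $\cB$ factor through the graded vector space $\widetilde H_*(X)$, and take direct sums to tensor products of algebras. The source of \eqref{E:gysin} is also a functor of $\widetilde H_*(X)$.
\end{proposition}

\begin{proof}
In each simplicial degree $V^{\otimes n}/Z_n$ is a free $\F\si_n$-module. Its invariants have a basis of orbit sums indexed by sets of $n$ simplices, so they form the exterior power $\Lambda^nV$. Under this identification the transfer product is the exterior product. Thus $\cB(X)=\pi_*\Lambda V$.

All three constructions are therefore obtained from functors applied to $V$ degree by degree. As Dold observed \cite{Dol58}, such functors preserve simplicial homotopies. The homotopy category of simplicial $\F$-vector spaces is equivalent, through $\pi_*$, to the category of non-negatively graded vector spaces. This gives the factorizations.

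Finally, $\Lambda(V\oplus V')=\Lambda V\otimes\Lambda V'$. Similarly $(V\oplus V')^{\otimes n}$ is the sum of the modules induced from the $\si_i\times\si_{n-i}$-modules $V^{\otimes i}\otimes V'^{\otimes(n-i)}$. Shapiro's lemma and the K\"unneth theorem complete the proof.
\end{proof}

Indecomposables take tensor products to direct sums. So $Q\cA$ and $Q\cB$ are additive functors of $\widetilde H_*(X)$, and there are natural decompositions
\begin{equation}\label{E:additive}
Q\cA(X)=\bigoplus_q\widetilde H_q(X)\otimes Q\cA(S^q),\qquad Q\cB(X)=\bigoplus_q\widetilde H_q(X)\otimes Q\cB(S^q).
\end{equation}
Here $\xi\otimes\alpha$ is the image of $\alpha$ under a linear map $\widetilde\F[S^q]\to V$ which represents $\xi$. In the setting of Proposition~\ref{P:duality}, if $\xi$ is dual to $x\in H^{d-q}(M)$ and $\alpha$ is represented by $c\in H^*(\si_n)$, then $\xi\otimes\alpha$ is represented by $c\cdot P_n(x)$.

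\subsection{Leading terms}

The map $r$ and the ideal $\cI$ use the diagonal of $X$, so they need not respect the decompositions \eqref{E:additive}. We can nevertheless identify their leading terms. In either decomposition, let $F_{<q}$ be the sum of the terms with index less than $q$.

\begin{theorem}\label{T:leading}
Let $\xi\in\widetilde H_q(X)$ and $\alpha\in Q\cA(S^q)$.
\begin{enumerate}
\item $r(\xi\otimes\alpha)\equiv\xi\otimes r(\alpha)$ modulo $F_{<q}$.
\item If $\alpha$ is in the image of $\cI(S^q)$, then $\xi\otimes\alpha$ is in the image of $\cI(X)$ modulo $F_{<q}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Both statements are linear in $\xi$. The reduced cellular $q$-cycles of $X$ are spanned by the non-zero cycles whose support is minimal under inclusion. So we may assume that $\xi$ is represented by such a cycle.

Let $N\subset X$ be the union of the base point, the $(q-1)$-skeleton and the simplices in that cycle. Then $N$ has dimension $q$. By minimality $\widetilde H_q(N)$ has a single non-zero element $\zeta$. Collapsing all of $N$ except for one open $q$-cell gives maps
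$$X\xleftarrow{\ i\ }N\xrightarrow{\ p\ }S^q,$$
with $i_*\zeta=\xi$ and $p_*\zeta\ne0$. By \eqref{E:additive},
$$Q\cA(N)=\bigl(\zeta\otimes Q\cA(S^q)\bigr)\oplus F_{<q},$$
and $p_*$ is the projection onto the first summand. The same holds for $Q\cB(N)$. Since $i_*$ preserves $F_{<q}$ and $\cI$ and commutes with $r$, it suffices to prove both statements for $N$ and $\zeta$.

For (1), naturality gives $p_*r(\zeta\otimes\alpha)=r(\alpha)$, which is the claim.

For (2), observe that $\alpha$ is represented by a sum of elements in the images of the maps \eqref{E:gysin} for $S^q$. The map $p$ is split surjective on homology. So by Proposition~\ref{P:exponential} it is surjective on the sources of those maps. Thus $\alpha=p_*\beta$ for some $\beta$ in the image of $\cI(N)$, and then $\beta\equiv\zeta\otimes\alpha$ modulo $F_{<q}$.
\end{proof}

\section{Presentation of the cohomology of configuration spaces}\label{S:presentation}

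\begin{theorem}\label{T:main}
Let $M$ be the interior of a compact smooth $d$-manifold with possibly empty boundary, and let $H=H^*(M;\F)$.
\begin{enumerate}
\item For every $n$, restriction induces an isomorphism of rings
$$H^*(B_nM;\F)\cong H^*(\si_n;H^{\otimes n})/I_n.$$
The ideal $I_n$ is spanned by the classes
$$\tr_{(\si_2\wr\si_a)\times\si_{n-2a}}^{\si_n}\bigl((c\cdot P_a(z))\times y\bigr),$$
where $a\le n/2$ is a power of two, $c\in H^*(\si_a)$, $y\in H^*(\si_{n-2a};H^{\otimes(n-2a)})$, and $z$ is a homogeneous element of the ideal $J$ described by Proposition~\ref{P:haefliger}.

\item Choose a homogeneous basis of $H$. Then $\bigoplus_nH^*(B_nM;\F)$ has a basis consisting of all transfer products of distinct classes from the following list:
\begin{itemize}
\item the basis elements $x$, in weight one;
\item the classes $w^m\cdot P_{2^k}(x)$, in weight $2^k$, where $k\ge1$, $x$ is a basis element, and $m=(m_0,\dots,m_{k-1})$ satisfies $|m|<d-|x|$.
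\end{itemize}
\end{enumerate}
\end{theorem}

\begin{proof}
Let $X$ triangulate $M^+$, and use the identifications of Proposition~\ref{P:duality}. Let $\xi$ run through the basis of $\widetilde H_*(X)$ which is Poincar\'e dual to the chosen basis of $H$. The classes listed in (2) represent the elements
$$\xi\otimes\alpha\in Q\cA(X),\qquad\alpha\in G_{|\xi|}.$$

By Theorem~\ref{T:euclidean}, the set $G_q$ spans $Q\cA(S^q)$ modulo the image of $\cI(S^q)$. By Theorem~\ref{T:leading}(2) and induction on $q$, the elements $\xi\otimes\alpha$ then span $Q\cA(X)$ modulo the image of $\cI(X)$. So the listed classes generate the algebra $\cA(X)/\cI(X)$. By Lemma~\ref{L:squares}, this algebra is spanned by their square-free products.

Again by Theorem~\ref{T:euclidean}, $r(G_q)$ is a basis of $Q\cB(S^q)$. By Theorem~\ref{T:leading}(1), the elements $r(\xi\otimes\alpha)$ form a basis of $Q\cB(X)$. Proposition~\ref{P:exponential} gives $\cB(X)\cong\bigotimes_\xi\cB(S^{|\xi|})$, which is an exterior algebra, finite-dimensional in each weight. Any homogeneous lifts of a basis of its indecomposables are therefore exterior generators.

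Thus $r$ takes a spanning set of $\cA(X)/\cI(X)$ bijectively to a basis of $\cB(X)$. So $r$ is onto with kernel $\cI(X)=I(M)$. This proves (2). It also proves (1), since $I_n$ is the part of $I(M)$ of weight $n$.
\end{proof}

Counting the basis in (2) recovers the Betti numbers of \cite{LM88,BCT89}. The Steenrod operations on $H^*(B_nM)$ are those induced from the extended power.

\begin{corollary}\label{C:invariance}
The ring $H^*(B_nM;\F)$ is determined by $n$, the dimension $d$, the algebra $H$ with its Steenrod squares, the Stiefel--Whitney classes of $M$ and the diagonal class.

If $M$ is closed, it is determined by $n$ and by $H$ as an algebra over the Steenrod algebra. A map of closed manifolds which is an isomorphism on mod-two cohomology, such as a homotopy equivalence, induces isomorphisms of the $H^*(B_n;\F)$ as algebras over the Steenrod algebra.
\end{corollary}

\begin{proof}
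By Proposition~\ref{P:haefliger} and \eqref{E:steenrod}, the listed data determine $J$ as a subspace of $H^*(\si_2;H\otimes H)$. The ideal $I_n$ is built from $J$ by external powers, products and transfers, which are all determined by the algebra $H$ through \eqref{E:nakaoka}.

If $M$ is closed then $H$ determines $d$ and the fundamental class. It then determines the diagonal class by Poincar\'e duality, and the Stiefel--Whitney classes by Wu's formula. Finally, a map as in the statement induces an isomorphism on $H^*_{\si_n}(M^n)$ which commutes with Steenrod operations. By what we have just shown, it preserves $I_n$.
\end{proof}

\begin{remark}
The Steenrod squares cannot be omitted, as is already visible for $n=2$. For closed $M$, Proposition~\ref{P:haefliger} gives the classical fact that $u^{d+k}$ vanishes on $B_2M$ exactly when the dual Stiefel--Whitney classes $\bar w_j(M)$ vanish for all $j\ge k$. The two linear $S^3$-bundles over $S^2$ have isomorphic cohomology rings, and for both $u$ spans $H^1(B_2M)$. But $u^6=0$ for the trivial bundle, while $u^7\ne0$ for the other.
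\end{remark}

Let $e_a=P_a(u)$ be the Euler class of the signed permutation representation of $\si_2\wr\si_a$. Let $W_a=(\si_2\wr\si_a)\times\si_{n-2a}$.

\begin{corollary}\label{C:index}
The mod-two Fadell--Husseini index of the ordered configuration space of $n$ points in $\R^d$, that is, the kernel of $H^*(\si_n)\to H^*(B_n\R^d)$, is
$$\sum_{a=2^j\le n/2}\tr_{W_a}^{\si_n}\bigl(e_a^{\,d}\cdot H^*(W_a)\bigr).$$
The number of generators of this ideal is bounded independently of $d$.
\end{corollary}

\begin{proof}
The classes supported on the linear subspace $\Delta^a$ are the multiples of the Euler class of its normal bundle, which is $e_a^d$. So the formula follows from Theorem~\ref{T:main} and Proposition~\ref{P:supports}. Transfers are $H^*(\si_n)$-linear, and each $H^*(W_a)$ is a finitely generated $H^*(\si_n)$-module by the Evens--Venkov theorem.
\end{proof}

\section{Individual rings}\label{S:examples}

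\subsection{Closed surfaces}

Let $M$ be a closed connected surface, with top class $z$. If $M$ is orientable, let $\{a_i,b_i\}$ be a symplectic basis of $H^1$ and set $\omega=\sum_ia_i\odot b_i$. Otherwise let $\{x_i\}$ be an orthonormal basis and set $\omega=\sum_iP_2(x_i)$. Checking the two restrictions in Proposition~\ref{P:haefliger} shows that $J$ is the free $\F[u]$-module on
$$\delta(1)=u^2+1\odot z+\omega,\qquad\delta(x)=uP_2(x)+x\odot z,\qquad\delta(z)=P_2(z),$$
where $x$ runs through a basis of $H^1$ and $1$ denotes the unit of $H$. With these formulae Theorem~\ref{T:main} presents $H^*(B_nM)$ for all $n$. If $M$ is not $S^2$ or $\R P^2$ then $B_nM$ is aspherical, so this is the mod-two cohomology ring of the surface braid group.

\subsection{Four points in Euclidean space}

The relations can be written in terms of ring generators by restricting to elementary abelian subgroups. We illustrate this for $n=4$. Recall from \cite{AM94} that
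$$H^*(\si_4)=\F[w_1,w_2,w_3]/(w_1w_3),$$
and that this ring is detected on $\si_2\times\si_2$ and $E_2$. The generators restrict to $(s+t,st,0)$ in $H^*(\si_2\times\si_2)=\F[s,t]$, and to $(0,\kappa_1,\kappa_0)$ on $E_2$. Define
\begin{align*}
&p_0=0,\quad p_1=w_1,&&p_j=w_1p_{j-1}+w_2p_{j-2},\\
&\pi_0=1,\quad\pi_1=w_2,\quad\pi_2=w_2^2,&&\pi_j=w_2\pi_{j-1}+w_3^2\pi_{j-3}.
\end{align*}

\begin{theorem}
For $d\ge2$,
$$H^*(B_4\R^d)=\F[w_1,w_2,w_3]\big/\bigl(w_1w_3,\ p_d,\ w_2p_{d-1},\ \pi_d,\ w_3\pi_{d-1},\ w_3^2\pi_{d-2}\bigr).$$
\end{theorem}

\begin{proof}
We apply Corollary~\ref{C:index}. For $a=1$, the $H^*(\si_4)$-module $\F[s,t]$ is generated by $1$ and $t$. The transfers of $s^d$ and $s^dt$ vanish on $E_2$. On $\si_2\times\si_2$ they restrict to $s^d+t^d$ and $st(s^{d-1}+t^{d-1})$. So they are $p_d$ and $w_2p_{d-1}$.

For $a=2$, we have $H^*(\si_2\wr\si_2)=\F[w_1,y,e_2]/(w_1y)$, where $y$ is the character which records the exchange of the two pairs. The classes $w_2$ and $w_3$ restrict to $e_2+y^2$ and $e_2y$, so this module is generated by $1$, $y$ and $y^2$. On $\si_2\times\si_2$, the transfer of $e_2^dy^j$ restricts to $(st)^d$ if $j=0$ and to zero otherwise. On $E_2$ it restricts to
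$$\sum_{\chi\ne0}(\kappa_0/\chi)^d\chi^j=\kappa_0^j\sum_{\chi\neq0}(\kappa_0/\chi)^{d-j}.$$
The three classes $\kappa_0/\chi$ are the roots of $\lambda^3+\kappa_1\lambda^2+\kappa_0^2$, so their power sums are the restrictions of the $\pi_j$. Thus the transfer is $w_3^j\pi_{d-j}$.
\end{proof}

For $d=2$ this ring has basis $1,w_1,w_2,w_3$, with all products of positive-degree classes zero, in agreement with Fuks \cite{Fuk70}. For $d=3$ the relation $\pi_3=0$ reads $w_2^3=w_3^2$, and this class is non-zero. So the monomials $w^m$ with $|m|\geq d$, which are omitted from the basis of Theorem~\ref{T:main}, need not vanish.

\end{document}
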